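\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defs}[thm]{Definitions}
\newtheorem{ntn}[thm]{Notation}
\newtheorem{rmd}[thm]{Reminder}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\DeclareMathOperator{\ann}{ann}
\DeclareMathOperator{\Ass}{Ass}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\def\N{\mathbb N}
\def\nn{\mathbb N_0}
\def\fa{{\mathfrak a}}
\def\fb{{\mathfrak b}}
\def\fk{{\mathfrak k}}
\def\fm{{\mathfrak m}}
\def\fp{{\mathfrak p}}
\def\fq{{\mathfrak q}}
\def\lra{\longrightarrow}

\begin{document}

\title[TEST EXPONENTS FOR COHOMOLOGICAL DIMENSION]{TEST EXPONENTS FOR
COHOMOLOGICAL DIMENSION, AND TOP LOCAL COHOMOLOGY MODULES}
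\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 13D45, 13A35; Secondary 13N10, 14B15, 16S36}


\keywords{Top local cohomology, cohomological dimension, Frobenius
homomorphism, skew polynomial ring, test exponent, support, annihilator,
Matlis dual.}

\begin{abstract}
Let $\fa$ be an ideal of a commutative Noetherian ring $R$, and let $H$ be
the last non-zero local cohomology module of $R$ with respect to $\fa$. As
$H$ is a direct limit, deciding whether it vanishes at a prime, or is
killed by a given element, appears to involve infinitely many conditions.

Sharp used the Frobenius action on local cohomology to reduce the tests for
membership of the tight closure of a parameter ideal to a single test. We
carry this idea over to cohomological dimension. In prime characteristic,
one system of linear equations decides, at all primes simultaneously,
whether a given bound on the cohomological dimension holds. Consequently
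top local cohomology modules have closed support, whatever the
singularities of $R$ and the number of generators of $\fa$.

A second argument works over every field. It shows that $H$ is
faithful whenever $R$ is a domain containing a field, which answers a
question of Hochster and Jeffries. It also proves Hellus's conjecture on
the Matlis dual of $H$ for all local rings containing a field.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{\sc Introduction}

All rings in this paper are commutative and Noetherian, apart from one skew
polynomial ring. We fix a ring $R$, an ideal $\fa$ of $R$ and a finitely
generated $R$-module $M$; hypotheses on the characteristic are stated where
they are needed. The {\em cohomological dimension\/} of $M$ with respect to
$\fa$ is
$$
\cd(\fa,M) := \sup\{ i : H^i_{\fa}(M) \neq 0\}.
$$
It is $-\infty$ if $M = \fa M$. Otherwise it is a non-negative integer $c$,
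and we call $H^c_{\fa}(M)$ the {\em top local cohomology module\/} of $M$.
We study two problems about this module.

The first is whether its support is closed. Huneke, Katz and Marley
\cite{HKM} studied this question for local cohomology in general, and for
the top degree in particular. Counting associated primes does not settle
it, since a top local cohomology module can have infinitely many
\cite{Kat02}. The answer is known to be positive when $\cd(\fa,R) \leq 2$ or
$R$ is local of dimension at most four \cite{HKM}, and for the irrelevant
ideal of a standard graded ring \cite{RS}. In prime characteristic, and for
$M = R$, it is known when $\fa$ is generated by $\cd(\fa,R)$ elements
\cite{Kat06}. It is also known, in every degree, for special classes of
rings of prime characteristic, such as regular rings \cite{HS,Lyu97} and
hypersurfaces \cite{HNB,KZ}.

The second problem is to find the annihilator. For local $R$ and
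$c = \cd(\fa,R) > 0$, Lynch \cite{Lyn} conjectured that
$\dim R/\ann H^c_{\fa}(R) = \dim R/\Gamma_{\fa}(R)$. This is false in
general \cite{Bah,SW}. For a domain it says that $H^c_{\fa}(R)$ is
faithful. That holds for regular local rings containing a field
\cite{HK,Lyu93}, but Datta, Switala and Zhang \cite{DSZ} found a top local
cohomology module of $\mathbb Z_2[[X_0,\ldots,X_5]]$ which is killed by $2$.
There remains the question, considered by Hochster and Jeffries \cite{HJ},
of whether $H^c_{\fa}(R)$ is faithful for every domain containing a field.
They proved that it is when the characteristic is prime and $\fa$ is
generated by $c$ elements. A conjecture of Hellus \cite{Hel} goes further:
if $R$ is local and $\fa$ is generated by $c \geq 1$ elements, then the
associated primes of the Matlis dual of $H^c_{\fa}(R)$ should be exactly the
primes $\fp$ with $H^c_{\fa}(R/\fp) \neq 0$.

The idea of a single test, which we apply to the first problem, comes from
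Sharp's work \cite{Sha} on the test exponents of
Hochster and Huneke \cite{HH}. Sharp treats top local cohomology as a module
over the Frobenius skew polynomial ring $R[x,f]$. The action of $x$ turns a
relation at one Frobenius level into relations at all levels, and a chain
condition makes the choice of level uniform. Our treatment of supports has similar features. Our
modules need not be Artinian, so we cannot use his descending chains or the
Hartshorne--Speiser--Lyubeznik Theorem. The relation that we transport is a
partial homotopy between Koszul complexes, and our chain is an ascending
chain of ideals. The results are as follows.

\begin{enumerate}
\item If $R$ has prime characteristic, then
$\bigcup_{i \geq c}\Supp H^i_{\fa}(M)$ is closed for every $c$. In
particular, every top local cohomology module has closed support (Theorem
\ref{exponent} and Corollary \ref{closed}).
\item If $R$ contains a field, then the annihilator of the top local
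cohomology module of $M$ is given by an explicit formula (Theorem
\ref{annthm}). The question of Hochster and Jeffries has a positive answer,
and Lynch's conjecture holds for equidimensional local rings containing a
field (Corollary \ref{faithful}).
\item Hellus's conjecture holds for every local ring containing a field,
with no condition on the number of generators of $\fa$ (Theorem
\ref{hellus}).
\end{enumerate}

The example in \cite{DSZ} shows that the field is needed in the last two
statements. We do not settle the support problem in characteristic zero,
where our test fails (Remark \ref{roberts}).

\section{\sc Koszul complexes and the action of $R[x,f]$}
\label{ko}

\begin{ntn}
\label{nt}
We write $\N$ and $\nn$ for the sets of positive and non-negative integers.
Fix generators $a_1,\ldots,a_n$ of $\fa$. For $J \subseteq \{1,\ldots,n\}$,
put $a_J := \prod_{j \in J}a_j$. For $t \in \N$, let $K(t)$ be the
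cohomological Koszul complex on $a_1^t,\ldots,a_n^t$. Thus $K(t)^i$ is free
on symbols $\varepsilon_J$ with $|J| = i$, and
$$
d\varepsilon_J = \sum_{j \notin J}(-1)^{|\{k \in J \,:\, k<j\}|}\,
a_j^t\,\varepsilon_{J \cup \{j\}}.
$$
For $s \leq t$, the chain map $\kappa_{s,t} : K(s) \lra K(t)$ sends
$\varepsilon_J$ to $a_J^{t-s}\varepsilon_J$. The direct limit of these
complexes is the \v{C}ech complex, so that
$H^i_{\fa}(R) = \varinjlim_t H^i(K(t))$; see \cite[Chapter 5]{BS}.

Suppose that $R$ has prime characteristic $p$, with Frobenius homomorphism
$f$, and let $q = p^e$. If $g$ is a homomorphism between free modules with
given bases, then $g^{[q]}$ denotes the homomorphism obtained by raising
the entries of its matrix to the $q$-th power. This operation respects sums
and composites. It takes the differential of $K(t)$ to that of $K(qt)$, and
$\kappa_{s,t}$ to $\kappa_{qs,qt}$.

The additive chain maps $K(t) \lra K(pt)$ given by
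$\sum r_J\varepsilon_J \mapsto \sum r_J^p\varepsilon_J$ induce the usual
Frobenius action $x$ on $H^i_{\fa}(R)$. This makes $H^i_{\fa}(R)$ a left
module over the skew polynomial ring $R[x,f]$, in which $xr = r^px$ for
$r \in R$.
\end{ntn}

\begin{rmd}
\label{rm}
Besides the Independence Theorem and the Flat Base Change Theorem
\cite[4.2.1, 4.3.2]{BS}, we need two standard facts.
\begin{enumerate}
\item[(i)] Suppose that $\cd(\fa,R) \leq c$. Descending induction shows that
$H^i_{\fa}$ vanishes on all $R$-modules for $i > c$. Hence $H^c_{\fa}$ is
right exact. As it commutes with direct sums, there is an isomorphism
$H^c_{\fa}(L) \cong H^c_{\fa}(R) \otimes_R L$, natural in the $R$-module $L$.
\item[(ii)] If $L$ is finitely generated and $\Supp L \subseteq \Supp M$,
then $\cd(\fa,L) \leq \cd(\fa,M)$, by \cite[Theorem 2.2]{DNT}. In
particular, $\cd(\fa,M) = \cd(\fa,R/\ann M)$.
\end{enumerate}
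\end{rmd}

We now describe the test.

\begin{defs}
\label{df}
For $c \in \nn$ and $t \in \N$, let $W_{c,t}$ be the cokernel of the map
$$
\bigoplus_{i \geq c}\Hom_R(K(1)^i,K(t)^{i-1}) \lra
\bigoplus_{i \geq c}\Hom_R(K(1)^i,K(t)^{i})
$$
which sends $(h^i)_{i \geq c}$ to $(dh^i + h^{i+1}d)_{i \geq c}$. Let
$\theta_{c,t} \in W_{c,t}$ be the class of $(\kappa^i_{1,t})_{i \geq c}$.
Thus $\theta_{c,t} = 0$ if and only if the finite system of linear equations
\begin{equation}
\label{eq}
\kappa^i_{1,t} = dh^i + h^{i+1}d \qquad (i \geq c)
\end{equation}
has a solution over $R$. For an $R$-algebra $R'$, the corresponding objects
formed from the images of $a_1,\ldots,a_n$ are $W_{c,t} \otimes_R R'$ and
$\theta_{c,t} \otimes 1$.

Put $\fb_{c,t} := \ann_R \theta_{c,t}$. Composition with $\kappa_{t,t+1}$
induces a map $W_{c,t} \lra W_{c,t+1}$ which sends $\theta_{c,t}$ to
$\theta_{c,t+1}$. Hence
$$
\fb_{c,1} \subseteq \fb_{c,2} \subseteq \fb_{c,3} \subseteq \cdots.
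$$
Let $\fb_c$ be the stationary value of this chain. Since $W_{c,t} = 0$ for
$c > n$, there is a least $t_0 \in \N$ such that $\fb_{c,t_0} = \fb_c$ for
all $c$. We call $t_0$ the {\em stability index\/} of $a_1,\ldots,a_n$.
\end{defs}

The following lemma holds in every characteristic.

\begin{lem}
\label{nec}
Let $c \in \nn$.
\begin{enumerate}
\item[(i)] If $(h^i)_{i > c}$ satisfies the equations \eqref{eq} for
$i > c$, then the image of
$$
\psi := \kappa^c_{1,t} - h^{c+1}d : K(1)^c \lra K(t)^c
$$
consists of cocycles.
\item[(ii)] If $\cd(\fa,R) < c$, then $\theta_{c,t} = 0$ for some $t \in \N$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) We have $d\psi = (\kappa^{c+1}_{1,t} - dh^{c+1})d = h^{c+2}dd = 0$.

(ii) We use descending induction on $c$, the case $c > n$ being trivial. By
induction there are $t$ and $(h^i)_{i>c}$ as in (i). As $H^c_{\fa}(R) = 0$,
the finitely many cocycles $\psi(\varepsilon_J)$ become coboundaries in
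$K(t')$ for some $t' \geq t$. Replace $t$ by $t'$, and each $h^i$ by
$\kappa_{t,t'}h^i$. Since $K(1)^c$ is free, there is then a map $h^c$ with
$dh^c = \psi$, and this is equation \eqref{eq} for $i = c$.
\end{proof}

In prime characteristic, one solution of \eqref{eq} gives solutions at all
Frobenius levels. All our results on supports rest on this.

\begin{thm}
\label{key}
Suppose that $R$ has prime characteristic $p$, and let $c \in \nn$.
\begin{enumerate}
\item[(i)] If $\theta_{c,t} = 0$ for a single $t \in \N$, then
$\cd(\fa,R) < c$.
\item[(ii)] Suppose that $\cd(\fa,R) \leq c$, and put $H := H^c_{\fa}(R)$.
For $e \in \nn$, let $L_e$ be the image of $H^c(K(p^e))$ in $H$. Then there
are elements $\eta_J \in H$, indexed by the subsets $J$ with $|J| = c$, such
that
$$
L_e \subseteq \sum_J Rx^e\eta_J \quad \mbox{for all } e \in \nn.
$$
In particular, $H$ is generated by $\binom{n}{c}$ elements as a left
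$R[x,f]$-module.
\end{enumerate}
\end{thm}

\begin{proof}
(i) Let $(h^i)_{i \geq c}$ solve \eqref{eq}, and let $q = p^e$. By \ref{nt},
$$
\kappa^i_{q,qt} = d\,(h^i)^{[q]} + (h^{i+1})^{[q]}\,d \qquad (i \geq c),
$$
as maps $K(q)^i \lra K(qt)^i$. So $\kappa_{q,qt}$ sends every cocycle of
degree $i \geq c$ to a coboundary. Each element of $H^i_{\fa}(R)$ is
represented by a cocycle of some $K(p^e)$, and so $H^i_{\fa}(R) = 0$ for
$i \geq c$.

(ii) By Lemma \ref{nec}(ii), we have $\theta_{c+1,t} = 0$ for some $t$. Form
$\psi$ as in Lemma \ref{nec}(i), and let $\eta_J \in H$ be the class of
$\psi(\varepsilon_J)$. For $q = p^e$, we have
$$
\psi^{[q]} = \kappa^c_{q,qt} - (h^{c+1})^{[q]}\,d : K(q)^c \lra K(qt)^c,
$$
and $\psi^{[q]}(\varepsilon_J)$ is a cocycle which represents $x^e\eta_J$.
If $z = \sum z_J\varepsilon_J$ is a cocycle in $K(q)^c$, then
$\kappa_{q,qt}(z) = \psi^{[q]}(z) = \sum z_J\psi^{[q]}(\varepsilon_J)$. Hence
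the class of $z$ in $H$ is $\sum z_Jx^e\eta_J$. The last claim follows
because $H = \bigcup_e L_e$.
\end{proof}

\begin{rmk}
\label{roberts}
For $c = n$, the condition $\theta_{n,t} = 0$ says that
$(a_1\cdots a_n)^{t-1}$ lies in $(a_1^t,\ldots,a_n^t)R$, and Theorem
\ref{key}(i) is the argument behind the result of \cite{Kat06} quoted in
the Introduction. Totaro \cite{Tot} has used Frobenius in a related way, to
propagate finitely many vanishings for partially ample line bundles.

Theorem \ref{key}(i) is false in characteristic zero. Roberts \cite{Rob}
showed that $H^3_{(X_1,X_2,X_3)}(R) \neq 0$ for
$$
R = \mathbb Q[X_1,X_2,X_3,Y_1,Y_2,Y_3]\big/
\big(X_1^2X_2^2X_3^2 - Y_1X_1^3 - Y_2X_2^3 - Y_3X_3^3\big),
$$
although $\theta_{3,3} = 0$ for the sequence $X_1,X_2,X_3$.
\end{rmk}

\section{\sc Applications to supports}
\label{su}

The next theorem says that every power of $p$ which is at least the
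stability index is a test exponent for cohomological dimension, at all
primes of $R$ simultaneously.

\begin{thm}
\label{exponent}
Suppose that $R$ has prime characteristic $p$. Let $t_0$ be the stability
index of $a_1,\ldots,a_n$ (see\/ {\rm \ref{df}}), and let $p^{e_0} \geq t_0$.
For all $c \in \nn$ and $\fp \in \Spec R$, the following are equivalent:
\begin{enumerate}
\item[(i)] $\cd(\fa R_{\fp},R_{\fp}) < c$;
\item[(ii)] the system \eqref{eq} is soluble over $R_{\fp}$ for some
$t \in \N$;
\item[(iii)] the system \eqref{eq} is soluble over $R_{\fp}$ for
$t = p^{e_0}$.
\end{enumerate}
Consequently $\bigcup_{i \geq c}\Supp H^i_{\fa}(R) = V(\fb_c)$.
\end{thm}

\begin{proof}
Lemma \ref{nec}(ii) and Theorem \ref{key}(i), applied over $R_{\fp}$, show
that (i) and (ii) are equivalent. The system \eqref{eq} is soluble over
$R_{\fp}$ if and only if $\fb_{c,t} \not\subseteq \fp$. Since
$\fb_{c,t} \subseteq \fb_c = \fb_{c,p^{e_0}}$ for all $t$, each of (ii) and
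(iii) says that $\fb_c \not\subseteq \fp$. The last claim follows because
local cohomology commutes with localization.
\end{proof}

\begin{cor}
\label{closed}
Suppose that $R$ has prime characteristic. Then
$\bigcup_{i \geq c}\Supp H^i_{\fa}(M)$ is closed for every $c \in \nn$. In
other words, the function $\fp \mapsto \cd(\fa R_{\fp},M_{\fp})$ is upper
semicontinuous on $\Spec R$.

In particular, if $M \neq \fa M$, then the top local cohomology module of
$M$ has closed support, and so has only finitely many minimal associated
primes.
\end{cor}

\begin{proof}
We may assume that $M \neq 0$. By \ref{rm}(ii), applied over each $R_{\fp}$,
the function is unchanged when $M$ is replaced by $R/\ann M$. Now apply
Theorem \ref{exponent} to that ring.
\end{proof}

As Lemma \ref{nec} needs no hypothesis on the characteristic, the test also
compares characteristic zero with characteristic $p$. We state this
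geometrically. For a scheme $X$, let $\cd X$ be the supremum of the degrees
in which quasi-coherent sheaves on $X$ have non-zero cohomology.

\begin{cor}
\label{geom}
Let $X$ be an open subscheme of a projective scheme over a ring $A$. Let
$\fp \in \Spec A$ and $r \in \nn$, and suppose that
$\cd X_{A_{\fp}} \leq r$. Then there exists $g \in A \setminus \fp$ such
that $\cd X_{A'} \leq r$ for every $A_g$-algebra $A'$ of prime
characteristic.

In particular, if $A = \mathbb Z$ and $X_{\mathbb Q} \neq \emptyset$, then
$\cd X_{\mathbb F_p} \leq \cd X_{\mathbb Q}$ for all but finitely many
primes $p$.
\end{cor}

\begin{proof}
Write $X = \bigcup_{j=1}^n D_+(a_j) \subseteq \Proj R$, where $R$ is a
standard graded $A$-algebra and the $a_j$ are homogeneous of positive
degree. Put $\fa := (a_1,\ldots,a_n)R$. For an $A$-algebra $A'$, comparison
of \v{C}ech complexes gives
$$
H^{i+1}_{\fa}(R \otimes_A A') \cong
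\bigoplus_{m \in \mathbb Z}H^i(X_{A'},\mathcal O(m)) \qquad (i \geq 1).
$$
Every quasi-coherent sheaf on $X_{A'}$ is a quotient of a direct sum of
sheaves $\mathcal O(m)$. By descending induction on the degree, it follows
that $\cd X_{A'} \leq r$ if and only if $H^i_{\fa}(R \otimes_A A') = 0$ for
all $i \geq r+2$.

Lemma \ref{nec}(ii), applied over $R \otimes_A A_{\fp}$, now provides
$t \in \N$ and $g \in A \setminus \fp$ with $g\theta_{r+2,t} = 0$. If $A'$ is
an $A_g$-algebra of prime characteristic, then $\theta_{r+2,t}$ vanishes over
$R \otimes_A A'$, and Theorem \ref{key}(i) applies.
\end{proof}

\section{\sc Applications to annihilators}
\label{an}

We next transport a relation of a different kind, namely $rH = 0$, where
$H$ is a top local cohomology module. We write $k(\fq)$ for the residue
field of $R_{\fq}$. The first lemma is well known.

\begin{lem}
\label{att}
Let $G$ be any $R$-module, and let $\fq$ be a minimal prime of $\ann G$.
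Then $G/\fq G$ is a faithful $R/\fq$-module.
\end{lem}

\begin{proof}
There exist $z \notin \fq$ and $m \in \N$ with $z\fq^m \subseteq \ann G$. If
$yG \subseteq \fq G$, then $zy^mG \subseteq z\fq^mG = 0$. Thus
$zy^m \in \fq$, and so $y \in \fq$.
\end{proof}

\begin{lem}
\label{fibre}
Suppose that $\cd(\fa,R) \leq c$, and put $H := H^c_{\fa}(R)$. Let $\fq$ be a
prime such that $H/\fq H$ is faithful over $R/\fq$. Let
$\lambda : R \lra S$ be a module-finite ring homomorphism, and let $L$ be a
finitely generated $S$-module. If $s \in S$ kills
$H^c_{\lambda(\fa)S}(L)$, then $s$ kills $k(\fq) \otimes_R L$.
\end{lem}

\begin{proof}
By the Independence Theorem and \ref{rm}(i), we have
$H^c_{\lambda(\fa)S}(L) \cong H \otimes_R L$, naturally in $L$. Hence
$h \otimes sl = 0$ for all $h \in H$ and $l \in L$.

Let $\ell : L \lra R/\fq$ be $R$-linear. On applying $1 \otimes \ell$, we see
that $\ell(sl)$ kills $H/\fq H$, so that $\ell(sl) = 0$. As $L$ is finitely
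generated over $R$, these maps $\ell$ span the dual of the vector space
$k(\fq) \otimes_R L$. So $sl$ has zero image in that space.
\end{proof}

\begin{rmk}
\label{frob}
In the situation of Lemma \ref{fibre}, suppose that $R$ has prime
characteristic $p$ and that $f$ is finite. Take $\lambda = f^e$ and
$L = S = R$. The ideal $\lambda(\fa)S = \fa^{[p^e]}$ has the same radical as
$\fa$, so that $H^c_{\lambda(\fa)S}(L)$ is $H$ again. The single relation
$rH = 0$ therefore gives $r/1 \in \fq^{[p^e]}R_{\fq}$ for every $e$, and so
$r/1 = 0$ in $R_{\fq}$.

What this uses is that local cohomology depends only on the radical of the
ideal. We can therefore replace the powers of $f$ by the infinitesimal
neighbourhoods of the diagonal, which exist in every characteristic. The
device is Grothendieck's notion of a stratification \cite{Gro}. For regular
rings it amounts to the $D$-module structure used in \cite{Lyu93} and
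\cite{DSZ}; the point here is that, in the top degree, regularity is not
needed.
\end{rmk}

\begin{lem}
\label{diag}
Let $(R,\fm)$ be a complete local ring with $\cd(\fa,R) \leq c$, and put
$H := H^c_{\fa}(R)$. Let $\fq$ be a prime such that $H/\fq H$ is faithful
over $D := R/\fq$. Suppose that $R$ contains a field or that $D$ has
characteristic zero. If $r \in R$ kills $H^c_{\fa}(M)$, then
$rM_{\fq} = 0$.
\end{lem}

\begin{proof}
If $R$ contains a field, let $V$ be a coefficient field. If not, the residue
characteristic is a prime $p$. In that case let $V$ be a complete discrete
valuation ring with uniformizer $p$, with a local homomorphism $V \lra R$
which induces an isomorphism of residue fields. Let $y_1,\ldots,y_m$
generate $\fm$, and let $Y = Y_1,\ldots,Y_m$ be indeterminates. The map
$V[[Y]] \lra R$ with $Y_j \mapsto y_j$ is surjective; call its kernel $\fk$.
Put
$$
C := R[[Y]]/\fk R[[Y]].
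$$

There are two homomorphisms $\lambda, \rho : R \lra C$. The first is induced
by the inclusion of the constants, and the second by
$R \cong V[[Y]]/\fk$. The substitution $Y_j \mapsto y_j$ defines a
homomorphism $\mu : C \lra R$, whose kernel $\Delta$ is generated by the
images of the $Y_j - y_j$. Both $\mu\lambda$ and $\mu\rho$ are the identity,
and so $\lambda$ and $\rho$ agree modulo $\Delta$.

Fix $t \in \N$, and put $S := C/\Delta^t$ and $L := S \otimes_{\rho} M$. Each
$\Delta^j/\Delta^{j+1}$ is finitely generated over $C/\Delta \cong R$, so
that $S$ is module-finite over $R$ by way of $\lambda$. The ideals
$\lambda(\fa)S$ and $\rho(\fa)S$ have the same radical. Hence, by
\ref{rm}(i),
$$
H^c_{\lambda(\fa)S}(L) = H^c_{\rho(\fa)S}(L)
\cong S \otimes_{\rho}(H \otimes_R M) \cong S \otimes_{\rho} H^c_{\fa}(M),
$$
and $\rho(r)$ kills this module. By Lemma \ref{fibre},
\begin{equation}
\label{kill}
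\rho(r) \ \mbox{ kills } \
k(\fq) \otimes_{\lambda}(C/\Delta^t) \otimes_{\rho} M
\quad \mbox{for every } t \in \N.
\end{equation}

Now put $C' := C/\lambda(\fq)C = D[[Y]]/\fk D[[Y]]$. Since
$C'/\Delta C' \cong D$, the ideal $\Delta C'$ is prime. Let $B$ be the
localization of $C'$ at this prime. The elements of
$\lambda(R \setminus \fq)$ are units in $B$, so that $B/\Delta^tB$ is an
algebra over $k(\fq) \otimes_{\lambda}(C/\Delta^t)$. By \eqref{kill}, we have
$\rho(r)(B \otimes_{\rho} M) \subseteq \Delta^t(B \otimes_{\rho} M)$ for all
$t$. Krull's Intersection Theorem shows that $\rho(r)$ kills
$B \otimes_{\rho} M$.

Finally, $V[[Y]]$ has the regular system of parameters $Y$ (if $V$ is a
field) or $Y,p$ (if it is not). By our hypotheses, this is a regular
sequence in $D[[Y]]$. The local criterion for flatness shows that
$V[[Y]] \lra D[[Y]]$ is flat, and therefore so is its base change
$\rho : R \lra C'$. The inverse image of $\Delta C'$ under $\rho$ is $\fq$.
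Hence $R_{\fq} \lra B$ is faithfully flat, and $rM_{\fq} = 0$.
\end{proof}

\begin{thm}
\label{annthm}
Suppose that $R$ contains a field and that $M \neq \fa M$. Put
$c := \cd(\fa,M)$ and
$$
\mathcal A := \{\fp \in \Supp M : H^c_{\fa}(R/\fp) \neq 0\}.
$$
Then
$$
\ann H^c_{\fa}(M) =
\{ r \in R : rM_{\fp} = 0 \mbox{ for all } \fp \in \mathcal A\}.
$$
\end{thm}

\begin{proof}
We may replace $R$ by $R/\ann M$. Then $\cd(\fa,R) = c$, by \ref{rm}(ii).
Put $H := H^c_{\fa}(R)$.

Suppose that $rM_{\fp} = 0$ for all $\fp \in \mathcal A$. Then $rM$ has a
finite filtration with factors $R/\fp$, where $\fp \notin \mathcal A$, and so
$H^c_{\fa}(rM) = 0$. Multiplication by $r$ on $H^c_{\fa}(M)$ factors through
this module, and is therefore zero.

Conversely, suppose that $r$ kills $H^c_{\fa}(M)$, and let
$\fp \in \mathcal A$. Then $H/\fp H \neq 0$, by \ref{rm}(i). Let $R'$ be the
completion of $R$ at a prime in the support of $H/\fp H$. By flat base
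change, $\cd(\fa R',R') \leq c$, the module $H' := H \otimes_R R'$ is
$H^c_{\fa R'}(R')$, and $r$ kills $H^c_{\fa R'}(M \otimes_R R')$. Also
$H'/\fp H' \neq 0$.

Let $\fq$ be a minimal prime of $\ann_{R'}(H'/\fp H')$. It contains $\fp R'$,
and so $H'/\fq H'$ is faithful over $R'/\fq$, by Lemma \ref{att}. Lemma
\ref{diag} gives $r(M \otimes_R R')_{\fq} = 0$. Let $\fq_0$ be the
contraction of $\fq$ to $R$. As $R_{\fq_0} \lra R'_{\fq}$ is faithfully flat,
$rM_{\fq_0} = 0$. Since $\fp \subseteq \fq_0$, it follows that
$rM_{\fp} = 0$.
\end{proof}

\begin{cor}
\label{faithful}
Suppose that $\fa \neq R$. Put $c := \cd(\fa,R)$ and $H := H^c_{\fa}(R)$.
\begin{enumerate}
\item[(i)] If $R$ contains a field, then $\ann H$ is contained in a minimal
prime of $R$. In particular, if $R$ is a domain containing a field, then $H$
is faithful.
\item[(ii)] If $R$ is an equidimensional local ring containing a field and
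$c > 0$, then $\dim R/\ann H = \dim R/\Gamma_{\fa}(R) = \dim R$.
\item[(iii)] If $R$ is a local domain of characteristic zero with residue
characteristic $p > 0$, then $H$ is either faithful or killed by a power of
$p$.
\end{enumerate}
\end{cor}

\begin{proof}
(i) Take $M = R$ in Theorem \ref{annthm}. A prime filtration of $R$ shows
that $\mathcal A$ is not empty. As $H^c_{\fa}$ is right exact, every prime
contained in a member of $\mathcal A$ belongs to $\mathcal A$. So
$\mathcal A$ contains a minimal prime $\fp$ of $R$, and
$\ann H \subseteq \fp$.

(ii) Since $c > 0$, we have $H \cong H^c_{\fa}(R/\Gamma_{\fa}(R))$, so that
$\Gamma_{\fa}(R) \subseteq \ann H$. Now use (i).

(iii) Suppose that no power of $p$ kills $H$. By faithful flatness, none
kills $H' := H \otimes_R \widehat R$. So some minimal prime $\fq$ of
$\ann_{\widehat R} H'$ does not contain $p$, and $\widehat R/\fq$ has
characteristic zero. By Lemmas \ref{att} and \ref{diag}, each $r \in \ann H$
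has zero image in $\widehat R_{\fq}$. It therefore has zero image in
$R_{\fq \cap R}$, and so $r = 0$.
\end{proof}

Hellus's conjecture asks for more than faithfulness: one element of the
Matlis dual must have zero annihilator. We obtain such an element from
Baire's Category Theorem. For earlier work on the associated primes of
Matlis duals, see Z\"oschinger \cite{Zos} and Lyubeznik--Y{\i}ld{\i}r{\i}m
\cite{LY}; the latter treats local cohomology of regular local rings of
prime characteristic.

\begin{lem}
\label{baire}
Let $A$ be a complete local domain, let $E$ be the injective envelope of its
residue field, and let $0 \neq u \in A$. Let $G$ be a faithful, countably
generated $A$-module in which each element is killed by a power of $u$.
Then there is a surjective homomorphism $G \lra E$.
\end{lem}

\begin{proof}
Write $G$ as the union of an ascending sequence of finitely generated
submodules $G_i$. The module
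$N := \Hom_A(G,E) = \varprojlim_i \Hom_A(G_i,E)$ is faithful. Give it the
inverse limit of the discrete topologies. It is then a complete metrizable
group, and so Baire's Theorem applies. Each $G_i$ is killed by a power of
$u$. Therefore
\begin{equation}
\label{open}
\mbox{every subgroup of $N$ with an interior point contains $u^sN$ for some
$s \in \N$.}
\end{equation}
By Matlis duality, each submodule $L$ of $E$ equals $(0:_E \ann L)$. In
particular, $\phi(G) = (0:_E \ann \phi)$ for all $\phi \in N$.

Suppose that $y \in A$ lies in every associated prime of $N$. Then $N$ is
the union of the closed subgroups $(0:_N y^j)$, $j \in \N$. One of them has
an interior point, and \eqref{open} gives $y^ju^sN = 0$ for some $j$ and
$s$. Hence $y = 0$.

Let $\mathcal P$ be the set of associated primes of $N$ which do not contain
$u$. If $y$ lies in every member of $\mathcal P$, then $uy$ lies in every
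associated prime of $N$, so that $y = 0$. Consequently
$E = \sum_{\fp \in \mathcal P}(0:_E \fp)$. As $E$ is countably generated,
the same equality holds for some countable subset $\mathcal P'$ of
$\mathcal P$.

For $\fp \in \mathcal P'$, let $Z_{\fp}$ be the kernel of $N \lra N_{\fp}$.
Then
$$
\phi \notin Z_{\fp} \iff \ann \phi \subseteq \fp \iff
\phi(G) \supseteq (0:_E \fp).
$$
For $g \in E$, the set $\{\phi \in N : g \notin \phi(G)\}$ is closed.
Letting $g$ run through a countable set of generators of $(0:_E \fp)$, we
see that $Z_{\fp}$ is a countable union of closed sets. Choose
$\phi_0 \in N$ with annihilator $\fp$. Since $u \notin \fp$, no $u^s\phi_0$
lies in $Z_{\fp}$. By \eqref{open}, the subgroup $Z_{\fp}$ has no interior
point, and so it is meagre.

By Baire's Theorem, some $\phi \in N$ lies outside $Z_{\fp}$ for all
$\fp \in \mathcal P'$. Its image contains
$\sum_{\fp \in \mathcal P'}(0:_E \fp) = E$.
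\end{proof}

\begin{thm}
\label{hellus}
Let $(R,\fm)$ be a local ring containing a field, and let $E$ be the
injective envelope of $R/\fm$. Suppose that $c \geq 1$ and
$\cd(\fa,R) \leq c$; the latter holds, for example, if $\fa$ is generated by
$c$ elements. Then
$$
\Ass_R \Hom_R(H^c_{\fa}(R),E) =
\{\fp \in \Spec R : H^c_{\fa}(R/\fp) \neq 0\}.
$$
\end{thm}

\begin{proof}
Put $H := H^c_{\fa}(R)$. If $\phi : H \lra E$ has prime annihilator $\fp$,
then $\phi$ is non-zero and factors through
$H/\fp H \cong H^c_{\fa}(R/\fp)$. So this module is non-zero.

Conversely, suppose that $H^c_{\fa}(R/\fp) \neq 0$. Then
$H^c_{\fa}(\widehat R/\fp\widehat R) \neq 0$. A prime filtration and the
right exactness of $H^c_{\fa}$ give a minimal prime $\fq$ of
$\fp\widehat R$ such that
$$
G := H^c_{\fa}(A) \cong H \otimes_R A \neq 0, \quad
\mbox{where } A := \widehat R/\fq.
$$
By going-down, $\fq \cap R = \fp$.

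Now $G$ is the top local cohomology module of $A$ with respect to $\fa A$,
and so it is faithful over $A$, by Corollary \ref{faithful}(i). It is
countably generated, by \ref{nt}. As $c \geq 1$, there exists
$0 \neq u \in \fa A$, and each element of $G$ is killed by a power of $u$.
Lemma \ref{baire} provides a surjection $G \lra (0:_E \fq)$. The composite
$H \otimes_R \widehat R \lra G \lra E$ is an element of
$$
\Hom_{\widehat R}(H \otimes_R \widehat R,E) \cong \Hom_R(H,E)
$$
whose annihilator in $\widehat R$ is $\fq$. Its annihilator in $R$ is
therefore $\fp$.
\end{proof}

We end by combining the results on supports and annihilators. The outcome
has the same form as a test exponent for tight closure: the test allows a
multiplier, and is performed at one Frobenius level only.

\begin{thm}
\label{final}
Suppose that $R$ has prime characteristic and that $\fa \neq R$. Let $H$ be
the top local cohomology module of $R$, and let $\eta_J \in H$ be as in
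Theorem\/ {\rm \ref{key}(ii)}. Let $u \in R$ lie in no minimal prime of $R$.

Then there exists $e_0 \in \nn$ with the following property: if
$\fp \in \Spec R$ and, for a single $e \geq e_0$, all the elements
$ux^e\eta_J$ have zero image in $H_{\fp}$, then $H_{\fp} = 0$.
\end{thm}

\begin{proof}
By Corollary \ref{closed}, the support of $H$ has finitely many minimal
members $\fp_1,\ldots,\fp_m$. Each $H_{\fp_i}$ is the top local cohomology
module of $R_{\fp_i}$, and so $uH_{\fp_i} \neq 0$, by Corollary
\ref{faithful}(i). Now $H$ is the ascending union of the submodules $L_e$ of
Theorem \ref{key}(ii). Hence there exists $e_0$ such that
$(uL_{e_0})_{\fp_i} \neq 0$ for all $i$.

Suppose that $H_{\fp} \neq 0$. Then $\fp$ contains some $\fp_i$, so that
$(uL_{e_0})_{\fp} \neq 0$. For every $e \geq e_0$, we have
$uL_{e_0} \subseteq uL_e \subseteq \sum_J Rux^e\eta_J$. Therefore some
$ux^e\eta_J$ has non-zero image in $H_{\fp}$.
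\end{proof}

\end{document}
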